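\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}

\begin{document}
\title{Decomposing Highly Connected Digraphs into Hamilton Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Hamilton decomposition of a digraph is a partition of its edges into directed Hamilton cycles. We prove that such decompositions do not require expansion. For $K=\log^C n$, a $K$-connected $d$-regular digraph with $d\ge K$ has one whenever no component of its bipartite double cover can be cut into two large parts by fewer than $Kd/2$ edges. In particular, every connected arc-transitive digraph and every vertex-primitive digraph of polylogarithmic degree has a Hamilton decomposition. So does every regular digraph whose two largest singular values differ by a large power of $\log n$.
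\end{abstract}
\maketitle

\section{Introduction}

A \emph{Hamilton cycle} of a digraph is a directed cycle containing every vertex. Two basic problems about a Hamiltonian digraph are to pack as many edge-disjoint Hamilton cycles as possible, and to cover the edges with as few as possible. In a $d$-regular digraph both problems have the trivial bound $d$. It is attained exactly when there is a \emph{Hamilton decomposition}, that is, a partition of the edges into Hamilton cycles.

The central result on such decompositions is due to K\"uhn and Osthus \cite{KO}. They found one in every large regular robust outexpander of linear degree, and thereby proved Kelly's conjecture for large tournaments. For sparse digraphs, the general results concern random or pseudorandom hosts. Ferber, Kronenberg and Long \cite{FKL} obtained asymptotically optimal packings and coverings of the random digraph $D_{n,p}$. Ferber, Sales and Shurman \cite{FSS} determined the covering number exactly for $\log^{20}n/n\le p\le 1/2$, and Ferber and Mond \cite{FM} determined the packing number for $p\ge\log^{15}n/n$.

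All these digraphs expand. For digraphs which do not, even a single Hamilton cycle is hard to find. Vertex-transitive digraphs are the classical example (see \cite{BHMSY}). In the undirected setting, Hamiltonicity is known for large connected Cayley graphs of degree at least $n^{1-c}$ \cite{BDMP}, and almost spanning cycles are known in connected vertex-transitive graphs of polylogarithmic degree \cite{CHS}.

Our main result replaces expansion by connectivity. Digraphs have no loops, and a digraph is \emph{simple} if it has no parallel edges (opposite edges are allowed). The \emph{double cover} $B(D)$ of a digraph $D$ on $V$ is the bipartite graph on two copies $V^+,V^-$ of $V$ with an edge $u^+v^-$ for each edge from $u$ to $v$. We write $\partial X$ for the set of edges with exactly one end in $X$.

\begin{theorem}\label{main}
There is a constant $C$ such that the following holds for $n\ge3$ and $K=\log^Cn$. Let $D$ be a simple $d$-regular digraph on $n$ vertices with $d\ge K$. Suppose that
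\begin{enumerate}
\item[(i)] the underlying undirected graph of $D$ is $K$-connected, and
\item[(ii)] for every component $Z$ of $B(D)$ and every $X\subseteq Z$,
\[|\partial X|\ge \tfrac d2\min\{|X|,\,|Z\sm X|,\,K\}.\]
\end{enumerate}
Then $D$ has a Hamilton decomposition. The same holds with parallel edges, provided that $d\le n^2$ and all multiplicities are at most $d/K$.
\end{theorem}

In a simple digraph, (ii) is automatic when one side has at most $d/2$ vertices. All other cuts need only $Kd/2$ edges, however large their sides are. A Hamilton decomposition forces $|\partial(S^+\cup S^-)|\ge2d$ for every $\emptyset\ne S\subsetneq V$, so this bound is optimal up to a polylogarithmic factor. Condition (i) alone is not enough: the blow-up of a directed triangle with one triangle reversed has no Hamilton decomposition \cite{Granet}.

The theorem contains that of K\"uhn and Osthus. Indeed, at linear degree, a cut $S^+\cup T^-$ with large sides and $o(n^2)$ edges has $|T|=|S|+o(n)$, which contradicts robust outexpansion. It also applies to many digraphs which are sparse or have large diameter.

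\begin{corollary}\label{cor}
With $K$ as above, a simple $d$-regular digraph $D$ on $n$ vertices has a Hamilton decomposition in each of the following cases.
\begin{enumerate}
\item[(a)] The second singular value of its adjacency matrix is at most $d-20K$.
\item[(b)] $D$ is connected and vertex-transitive, and each orbit of its automorphism group on edges has out-degree at least $20K$. This includes all connected arc-transitive digraphs with $d\ge20K$.
\item[(c)] $D$ is vertex-primitive and $d\ge20K$.
\item[(d)] $D$ is the line digraph of a strongly $20K$-edge-connected regular digraph.
\end{enumerate}
\end{corollary}

The proof in \cite{FSS} turns a covering by perfect matchings into a covering by Hamilton cycles, using the gap between the two largest degrees of $D_{n,p}$. Theorem~\ref{main} gives a deterministic reduction which needs no such gap.

\begin{corollary}\label{cover}
Let $D$ be a simple digraph on $n$ vertices with minimum semidegree $\delta$, whose edges can be covered by $k$ of its $1$-factors. Suppose that $k-\delta+1\le k/(4K)$, and that $|\partial X|\ge\frac k2\min\{|X|,2n-|X|,4K\}$ for all $X\subseteq V^+\cup V^-$. Then $D$ can be covered by $k$ Hamilton cycles.
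\end{corollary}

Section~\ref{s2} contains an overview and our tools, and Section~\ref{s3} constructs fractional matchings. The main construction, an absorber for three linear forests, is in Section~\ref{s4}. We use it to cover almost all edges in Section~\ref{s5} and the remaining ones in Section~\ref{s6}. The theorem and its corollaries are proved in Section~\ref{s7}.

\section{Overview and preliminaries}\label{s2}

\subsection{Proof overview}

As in \cite{KO}, we reserve a regular digraph, cover almost all other edges by Hamilton cycles, and decompose the reserve together with the leftover. The almost covering uses layered matchings completed by reserved edges, in the spirit of \cite{FKL}. Flows then turn the leftover into perfect matchings of small sets which were fixed in advance. Each such matching is completed to a $1$-factor by reserved edges, and it remains to merge the cycles of these $1$-factors.

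To do so, we exchange the edges of two $1$-factors along short cycles of $B(D)$. An exchange permutes up to $O(\log n)$ paths in each factor. In an expander its effect can be controlled by joining these paths, as in the comparators of \cite{HMMP}. Our digraph may have no short directed cycle, so we can afford very few such joins. Instead, we send one bundle of paths through many layers of exchanges and let it be permuted arbitrarily. The bundle can absorb more cycles than it has paths. A smaller bundle then absorbs it in turn, in the manner of iterative absorption \cite{KKO}. After $O(\log n)$ rounds so few paths remain that we can join them as we wish. Exchanges among three factors remove the parity obstruction.

We identify the edges of $D$ with those of $B(D)$, and call $v^+$ and $v^-$ \emph{twins}. A matching between $V^+$ and $V^-$ is \emph{acyclic} if it contains no directed cycle on $V$. Weighted graphs may have parallel edges, and edges of weight zero are deleted. For weights $x$, we write $x(A,A')$ for the weight between $A$ and $A'$, and $\deg x$ for the vector of weighted degrees.

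\begin{definition}
A weighted graph $(G,x)$ is a \emph{$K$-network} if all degrees lie in $[1,2]$, the weight between any two vertices is at most $1/K$, and
\[x(\partial X)\ge\tfrac12\min\{|X|,|V(G)\sm X|,K\}\quad\text{for all }X.\]
A weighted digraph with all in- and out-degrees $1$ is \emph{$K$-good} if its underlying graph and every component of its double cover are $K$-networks. A $d$-regular digraph always carries the weights $x_e=1/d$.
\end{definition}

The first two conditions already give $x(\partial X)\ge|X|/2$ for $|X|\le K/2$. This has the following consequence.

\begin{fact}\label{weak}
If the definition of a $K$-network holds with $1/P$ in place of $1/2$, where $P\ge2$, then the graph is a $K/P$-network.
\end{fact}

From now on, digraphs have at most $n$ vertices and degree at most $n^2$, and $L=\log n$. Outside Section~\ref{s7}, we let $n\to\infty$ with $L^{\omega(1)}=K\le n$. A quantity is \emph{moderate} if it is at most $L^{O(1)}$, and \emph{tiny} if it is at most $K^{-\Omega(1)}$. The words \emph{network} and \emph{good} refer to some parameter $K^{\Omega(1)}$, which we may rename $K$ within a proof. An event holds \emph{whp} if it has probability $1-n^{-\omega(1)}$.

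\subsection{Concentration bounds}

We use the inequalities of Chernoff, Bernstein and McDiarmid (see \cite{JLR}). Suppose that independent random variables are attached to the vertices of a network, with $O(1)$ variables at each vertex and $O(1)$ vertices for each variable. A random quantity belonging to a vertex or an edge is \emph{local} if it depends only on the variables at that vertex, or at the ends of that edge. A random set is local if its indicators are. McDiarmid's inequality gives the following.

\begin{lemma}\label{conc}
Let $\xi_e$ be local with $|\xi_e|\le b$, let $F$ be a set of edges of a $K$-network, and put $\Sigma=\sum_{e\in F}x_e\xi_e$. Then
\[\PP\big(|\Sigma-\EE\Sigma|>\eps x(F)\big)\le2\exp\big(-\Omega(\eps^2x(F)/b^2)\big).\]
If all edges of $F$ contain $v$, then, given the variables at $v$, a deviation larger than $\eps$ from the conditional mean has probability at most $2\exp(-\Omega(\eps^2K/b^2))$.
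\end{lemma}

\subsection{Graph theoretical results}

For a function $z$ on the vertices of a bipartite graph with parts in $V^+$ and $V^-$, put $z[X]=z(X\cap V^+)-z(X\cap V^-)$. Note that $(\deg f)[X]$ is a signed sum of the values of $f$ on $\partial X$. The next lemma is a standard form of the max-flow min-cut theorem and of flow integrality.

\begin{lemma}\label{flow}
In a bipartite graph with capacities $c$, suppose that $|z[X]|\le c(\partial X)$ for all $X$. Then $z=\deg f$ for some $f$ with $|f_e|\le c_e$. Moreover, a weighting with values in $[0,1]$ and integer degrees can be changed into a $0/1$ weighting with the same degrees, keeping its integer values.
\end{lemma}

In particular, regular bipartite multigraphs decompose into perfect matchings. We also need to count cuts. Karger's bound \cite{Karger} says that a weighted graph on $N$ vertices with minimum cut at least $\lambda$ has at most $N^{2j}$ cuts of weight at most $j\lambda$, for each integer $j\ge1$. The splitting theorem of Lov\'asz \cite{Lovasz} says that a vertex of an Eulerian multigraph can be split off completely, preserving the edge-connectivities between the other vertices. Splitting increases no cut. After scaling and rounding the weights to even integers, we may split off all vertices outside a given set, and obtain the following.

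\begin{lemma}\label{count}
Suppose that every cut separating two vertices of a set $T$ has weight at least $\lambda$. Then the sets $X$ with $x(\partial X)\le t$ have at most $2N^{5t/\lambda}$ different intersections with $T$.
\end{lemma}

A network has too many cuts for a union bound when vertices are sampled. However, every cut is close to a member of a much smaller family.

\begin{lemma}\label{canon}
Every $K$-network $(G,x)$ has a family of \emph{canonical sets}, including the trivial sets $\emptyset$ and $V(G)$, with the following properties.
\begin{enumerate}
\item[(C1)] For every $X$ there is a canonical $X^*$ with $|X\triangle X^*|\le L^2x(\partial X)$, and hence with $x(\partial X^*)\le3L^2x(\partial X)$.
\item[(C2)] Nontrivial canonical sets have $x(\partial X)\ge\sqrt K$, and at most $2e^{t/\sqrt K}$ of them have $x(\partial X)\le t$.
\end{enumerate}
\end{lemma}

\begin{proof}
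Let $\phi=1/(20\log_2(2n))$. Call $S$ a \emph{cluster} if $|S|\ge2$ and $x(A,S\sm A)\ge\phi\min\{|A|,|S\sm A|\}$ for all $A\subseteq S$. A cluster has at least $\phi K$ vertices. Take a maximal family of disjoint clusters, and let $Z$ be the set of remaining vertices. Splitting along sparse cuts shows by induction that each $A\subseteq Z$ spans weight at most $\phi|A|\log_2|A|\le|A|/20$. In particular, the family is not empty.

For each subfamily, choose a set with minimum cut among those containing its clusters and avoiding the other clusters. These are the canonical sets. A cut separating two whole clusters has weight at least $\phi K/2$. Thus (C2) follows from Lemma~\ref{count} after contracting the clusters.

Given $X$, put $t=x(\partial X)$. Let $X^*$ correspond to the clusters with more than half of their vertices in $X$, and let $A=X\triangle X^*$. Then $|A\sm Z|\le t/\phi$. By minimality, each $v\in A\cap Z$ has edges of total weight at least $1/2$ outside $\partial X^*$. Each of these lies in $\partial X$ or has its other end in $A$. Hence $|A\cap Z|/2\le t+|A\cap Z|/10+2t/\phi$, which gives (C1).
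\end{proof}

If the components of a graph are networks, its canonical sets are those of its components. By (C2), we may take a union bound over events indexed by nontrivial canonical sets whenever their probabilities are at most $2\exp(-x(\partial X)/K^{1/3})$. In particular, for moderate $b$, whp the sums in Lemma~\ref{conc} over all canonical cuts are within a tiny multiple of $x(\partial X)$ of their means. The summands may depend on $X$. Likewise, sums of bounded local quantities over canonical sets $X$ are within a tiny multiple of $|X|$ of their means. We refer to these statements, and to the second part of Lemma~\ref{conc}, as \emph{concentration}. From (C1) we get the following.

\begin{fact}\label{extend}
If $|z(v)|\le\tau$ for all vertices and $|z(X)|\le\tau x(\partial X)$ for all canonical $X$, then $|z(X)|\le4L^2\tau x(\partial X)$ for all $X$. The same holds for $z[X]$.
\end{fact}

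\subsection{Properties of random subgraphs}

We begin with Karger's edge sampling argument \cite{Karger}.

\begin{lemma}\label{sample}
Let $0<\eps\le1$, and let $(G,y)$ have $O(n)$ vertices and oriented edges. Suppose that all its nonempty cuts have weight at least $L^2/\eps^2$. Let $\xi_e\in[0,1]$ be independent with $\EE\xi_e\le y_e$. Then whp, for every $X$, the sums of $\xi$ over $\partial X$ and over the edges leaving $X$ are within $\eps y(\partial X)$ of their means.
\end{lemma}

\begin{proof}
Work in one component. A cut of weight $t$ fails with probability $e^{-\Omega(\eps^2t)}$, and by Lemma~\ref{count} there are $e^{O(\eps^2t/L)}$ cuts of weight at most $2t$.
\end{proof}

Let $y$ be a weighting of a bipartite graph with $y_e\le1/2$ and all degrees equal to an integer $r$. To \emph{round $y$ with accuracy $\eps$}, declare each edge independently \emph{fixed} with probability $(1-\eps)y_e$, \emph{spare} with probability $2\eps y_e$, and unused otherwise. The accuracy is $1/4$ unless specified.

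\begin{lemma}\label{round}
Suppose that $\eps\le1/4$ and all nonempty cuts of $y$ have weight at least $100L^2/\eps^2$. Then whp the fixed edges and some spare edges form a spanning $r$-regular graph $H$ with $\frac12y(\partial X)\le|\partial_HX|\le2y(\partial X)$ for all $X$.
\end{lemma}

\begin{proof}
Let $\xi$ be $1$ on fixed edges, $1/2$ on spare edges and $0$ elsewhere, so that $\EE\xi=y$. Apply Lemma~\ref{sample} with $\eps/10$ to $\xi$ and to the two indicators. Then $|(r-\deg\xi)[X]|\le\eps y(\partial X)/2$, and $\partial X$ contains at least $\eps y(\partial X)$ spare edges. Now use Lemma~\ref{flow} with capacity $1/2$ on the spare edges. The cut bounds follow from the estimates for the indicators.
\end{proof}

Several weightings can be rounded to edge-disjoint graphs, provided that for each edge the probabilities of being used sum to at most $1$.

The last tool says that induced subgraphs on random sets retain all cuts. Related results on connectivity and expansion appear in \cite{CGK,CHS,BJ}. The proof is in the appendix.

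\begin{proposition}\label{induced}
Let $W$ be a local random set in a network $(G,x)$. Suppose that $\PP(u,v\in W)\ge p$ for every edge $uv$, where $1/p$ is moderate. Then whp, for every $Y\subseteq W$, there is a set $X$ with $X\cap W=Y$ and
\[x(\partial X)\le(100/p)^2\,x(Y,W\sm Y).\]
\end{proposition}

\section{Finding fractional perfect matchings}\label{s3}

In this section $(B,x)$ is a bipartite graph whose components are networks, and $x$ is a \emph{fractional perfect matching}, meaning that all degrees are $1$.

\begin{definition}
A weighting $y$ of $B[U]$ is \emph{$P$-robust} if $y\le Px$, and for every $Y\subseteq U$ there is a set $X$ with $X\cap U=Y$ and $x(\partial X)\le Py(\partial Y)$. It is \emph{robust} if $P$ is moderate.
\end{definition}

By Fact~\ref{weak}, the components of a robust fractional perfect matching are networks.

\begin{lemma}\label{correct}
Let $W\subseteq U$ satisfy the conclusion of Proposition~\ref{induced} in each component. Let $y\le Px$ be a weighting of $B[U]$ with $y\ge x/P$ inside $W$, and with $y(v,W)\ge1/P$ for all $v\in U$. Then $y$ is $P'$-robust, where $P'$ is polynomial in $P$ and $1/p$.

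Suppose further that $z=1_U-\deg y$ satisfies $|z(v)|\le\tau$ for all $v$, and $|z[X]|\le\tau x(\partial X)$ for all canonical $X$. If $4L^2P'\tau\le1/2$, then $U$ has a robust fractional perfect matching $y'$ with $|y'-y|\le4L^2P'\tau y$.
\end{lemma}

\begin{proof}
Given $Y\subseteq U$, extend $Y\cap W$ to a set $X$ as in Proposition~\ref{induced}. If $X$ and $Y$ disagree at $v\in U$, then all edges from $v$ to $W$ lie in $\partial X\cup\partial Y$. So there are at most $P(y(\partial Y)+Px(\partial X))$ such vertices, and correcting $X$ at them proves robustness. By Fact~\ref{extend}, we then have $|z[Y]|\le4L^2P'\tau y(\partial Y)$ for all $Y\subseteq U$. Apply Lemma~\ref{flow}.
\end{proof}

Let $D$ be a good regular digraph. A $1$-factor $M$ on $V$, not necessarily contained in $D$, is \emph{thin} if $|\partial_MX|\le L^4x(\partial X)$ for all $X\subseteq V^+\cup V^-$. Rounding $\lceil L^3\rceil x$ and taking a perfect matching gives one with
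\begin{equation}\label{thin}
|\partial_MX|\le3L^3x(\partial X).
\end{equation}
Unions of edges of $M$ are nearly balanced across all cuts, which is why they have fractional perfect matchings. In the next two lemmas we put $y=0$ if the construction fails.

\begin{lemma}\label{sub}
Let $D$ be a good regular digraph and let $M$ be thin. Let $U^\circ\subseteq U$ be local random sets in $B(D)$, where $U$ is a union of edges of $M$ containing each of them with probability $w$. Suppose that $\PP(v\in U^\circ\mid v\in U)\ge2/3$ for every vertex $v$, and $\PP(u,v\in U^\circ)\ge p$ for every edge $uv$, where $1/p$ is moderate.

Then whp $U$ has a robust fractional perfect matching $y$ such that every edge of its support meets $U^\circ$, and $y\ge x/2$ inside $U^\circ$. Moreover, $\EE y_e=wx_e$ up to a tiny relative error.
\end{lemma}

\begin{proof}
Let $\chi_v=1_{U^\circ}(v)/\PP(v\in U^\circ\mid v\in U)$, so that $\chi_v\in\{0\}\cup[1,3/2]$. If the ends of $e=uv$ share no variable, put
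\[\tilde y_e=\frac{x_e}{w}\,1_U(u)1_U(v)\big(1-(\chi_u-1)(\chi_v-1)\big).\]
For the other edges, put $\tilde y_e=wx_e1_{U^\circ}(u)1_{U^\circ}(v)/\PP(u,v\in U^\circ)$. These exceptional edges have tiny total weight at each vertex. In both cases $\EE\tilde y_e=wx_e$, and $\tilde y\ge3x/4$ inside $U^\circ$.

Let $z=1_U-\deg\tilde y$. Given the variables at $v\in U$, each nonexceptional edge $e$ at $v$ has mean $x_e$. So whp every $z(v)$ is tiny. Next, $z[X]$ is a signed sum over $\partial_MX$ and $\partial X$, and it has mean zero since $\EE z=0$. As $M$ is thin, McDiarmid's inequality and (C2) show that $z[X]$ is a tiny multiple of $x(\partial X)$ for all canonical $X$. Finally, concentration gives $\tilde y(v,U^\circ)\ge1/4$ for all $v\in U$. Apply Proposition~\ref{induced} and Lemma~\ref{correct} with $W=U^\circ$.
\end{proof}

The second lemma forces all cycles to meet a prescribed set.

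\begin{lemma}\label{acyclic}
Suppose that some vertices of $B$ are grouped into disjoint nonadjacent pairs, each with one vertex in $V^+$ and one in $V^-$. Call the other vertices \emph{free}. Suppose that every vertex sends weight at least $\delta$ to free vertices, where $1/\delta$ is moderate.

Then there is a random labelling of the pairs by integers for which whp the following holds. There is a robust fractional perfect matching $y$ of $B$ such that, along each edge of its support between paired vertices, the label increases from $V^+$ to $V^-$. Moreover, $\EE y_e=x_e$ up to a tiny relative error.
\end{lemma}

\begin{proof}
Choose the labels independently and uniformly from $[m]$, where $m=\lceil4/\delta\rceil$. Multiply the weight of an edge from label $i$ to label $j$ by $m+1$ if $j=i+1$, by $1$ if $(i,j)=(1,m)$, and by $0$ otherwise. This factor has mean $1$. Its conditional mean $a_v$, given the label of one end $v$, is at most $1+2/m$.

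If a paired vertex $v$ sends weight $\phi_v$ to free vertices, multiply those edges by $(1-(1-\phi_v)a_v)/\phi_v$. This factor has mean $1$ and lies in $[1/2,1/\delta]$. Edges between free vertices are unchanged.

The resulting weighting $\tilde y$ has mean $x$. Every vertex has expected degree $1$, even given its own label. By concentration, $1-\deg\tilde y=\deg(x-\tilde y)$ satisfies the bounds in Lemma~\ref{correct} with tiny $\tau$. Apply that lemma with $W$ consisting of the free vertices, the vertices of $V^+$ labelled $1$, and the vertices of $V^-$ labelled $m$. Proposition~\ref{induced} applies to $W$ with $p=m^{-2}$.
\end{proof}

\section{Absorbing linear forests into Hamilton cycles}\label{s4}

Let $U\subseteq V^+\cup V^-$. An \emph{absorber for $U$} is a $3$-regular spanning subgraph $F$ of $B(D)-U$ with the following property. For any three acyclic perfect matchings $N_1,N_2,N_3$ of $U$, not necessarily in $D$, the multidigraph $F+N_1+N_2+N_3$ has a Hamilton decomposition.

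\begin{lemma}\label{absorber}
Let $D$ be a good regular digraph and let $M$ be thin. Choose each edge of $M$ independently with probability $w\le L^{-800}$, and let $U\subseteq V^+\cup V^-$ be the union of the chosen edges. Then whp $D$ contains an absorber for $U$.
\end{lemma}

\begin{proof}
Put $s=L^3$, $q=L^{-40}$, $\beta=q^{10}$ and $\alpha=\beta^2$, so that $w\le\alpha$. Call $v\in V$ \emph{touched} if $v^+$ or $v^-$ lies in $U$. Independently put each untouched vertex into at most one of the following classes:
\begin{itemize}
\item the \emph{reservoirs} $Q_1,\dots,Q_{\lceil L^{10}\rceil}$, with probability $q$ each;
\item $T_1,H_1,T_2$, with probability $\beta$ each, and $H_2$, with probability $30\beta$;
\item $A_0$ and $A'$, with probability $\alpha$ each.
\end{itemize}
Let $Q_0$ consist of the touched vertices and the last six classes, and let $Q=\bigcup_{i\ge0}Q_i$. Let $A=A_0\cup\{v:v^-\in U,\ v^+\notin U\}$.

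Form $\Gamma\subseteq D$ by independent sampling. An edge inside a reservoir, or between a reservoir and $Q_0$, is taken with probability $sx_e/q$. An edge from $T_1$ to $H_1$, or from $T_2$ to $H_2$, is taken with probability $sx_e/\beta$. Let $\Gamma_1,\Gamma_2$ be the simple bipartite graphs underlying these last two samples. Concentration for the classes, followed by Chernoff's bound for $\Gamma$, gives the following whp. Here $t=x(\partial X)$.
\begin{enumerate}
\item[(P1)] Every vertex has in- and out-weight $(1+o(1))\gamma$ to each class of probability $\gamma$, and total weight at most $100\beta$ to $Q_0$. In $\Gamma$, a reservoir vertex has in- and out-degree at most $2s$, and is joined to $Q_0$ by at most $s/10$ edges. A vertex of $Q_0$ has in- and out-degree between $s/2$ and $2s$ to each reservoir. All degrees of $\Gamma_1$ and $\Gamma_2$ lie in $[s/2,60s]$.
\item[(P2)] Let $X$ be canonical in $D$. The edges of $\partial X$ meeting $Q_0$ have weight at most $100\beta t$, and $|\partial_{\Gamma_1}X|\le2\beta st$. Also, $|X\cap(T_1\cup H_1)|\ge\beta|X|$ and $|X\cap(A\cup A')|\le4\alpha|X|$.
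\item[(P3)] Let $X$ be canonical in $B(D)$. Each of the following is at most $\sqrt q\,t$: the weight of the edges of $\partial X$ meeting $Q$, the number $|\partial_\Gamma X|$, and the number of chosen edges in $\partial_MX$.
\end{enumerate}

A \emph{link} is a path of $\Gamma$ with ends in $Q_0$ and nonempty interior inside one reservoir.

\begin{claim}\label{link}
Whp the following holds for every reservoir $Q_i$. Let $S,T\subseteq Q_0$ be disjoint, and suppose that
\begin{equation}\label{hall}
|S\cap X|\le|T\cap X|+\sqrt\beta\,x(\partial X)
\end{equation}
for all canonical $X$ in $D$. Then there are $|S|$ disjoint links through $Q_i$ from $S$ to $T$. The same holds for links from $T$ to $S$.
\end{claim}

\begin{proof}
For $Y\subseteq Q_i$, let $b=x(Y,Q_i\sm Y)$, counting both directions. Put $P=L^3q^{-4}$. Proposition~\ref{induced} and (C1) give a canonical $X$ with
\begin{equation}\label{close}
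x(\partial X)\le Pb,\qquad |(X\cap Q_i)\triangle Y|\le Pb.
\end{equation}
Let $z(v)$ be the out-weight minus the in-weight of $v$ in $D[Q_i]$, and let $z=0$ outside $Q_i$. The digraph $D$ is regular, and each edge lies in $Q_i$ with probability $(1\pm4\alpha)q^2$. So concentration gives $|z(v)|\le\alpha$, and $|z(X)|\le\alpha x(\partial X)$ for canonical $X$. By \eqref{close}, $|z(Y)|\le2\alpha Pb$. Hence each direction between $Y$ and $Q_i\sm Y$ has weight at least $b/3$.

All nontrivial cuts of $D[Q_i]$ have weight at least $q/2$. This follows from (P1) if one side has at most $\sqrt K$ vertices, and from Proposition~\ref{induced} otherwise. The bound persists in the graph $G_i$ obtained by adding two copies of each $v\in Q_0$, one with its edges to $Q_i$ and one with its edges from $Q_i$. Thus Lemma~\ref{sample} applies to both graphs, with weights $sx/q$ and any fixed $\eps>0$.

Suppose that the links from $S$ to $T$ do not exist. By Menger's theorem, some set $Z$ with $|Z|<|S|$ meets all links from $S$ to $T$ through $Q_i$. Let $k=|Z\cap Q_i|$. Let $Y\subseteq Q_i\sm Z$ consist of the vertices reachable in $\Gamma$ from $S\sm Z$ through $Q_i\sm Z$. At most $2sk$ edges of $\Gamma$ go from $Y$ to $Q_i\sm Y$, while sampling gives at least $sb/(4q)$. Hence $b\le8qk$.

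Take $X$ as in \eqref{close}, and extend $Y$ to a cut of $G_i$ by adding the copies of the vertices of $Q_0\cap X$. By (P1) and (P2), the edges of this cut which meet $Q_0$ have weight at most $200\beta Pb=o(b)$. So $\Gamma$ contains at most $sb/(100q)\le sk/10$ of them.

Each vertex of $S\sm(X\cup Z)$ or of $(T\cap X)\sm Z$ has at least $s/2$ edges of $\Gamma$ which lie in this cut or end in $Z\cap Q_i$. By (P1), there are at most $2k/5$ such vertices. Therefore \eqref{hall} gives
\[|S|\le|S\cap Z|+|T\cap Z|+2k/5+\sqrt\beta Pb\le|Z|,\]
a contradiction. The other direction is symmetric.
\end{proof}

By (C2), condition \eqref{hall} is automatic if $|S|\le|T|$ and $|S|$ is moderate. In particular, any prescribed pair can be linked. We now construct three linear forests, with colours $c\in\mathbb Z_3$. Each application of Claim~\ref{link} uses a new reservoir, and there will be $O(L^9)$ applications.

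\medskip\noindent\emph{Switches.}
A \emph{theta} is a union of three internally disjoint paths with the same two ends. Every multigraph on at most $n$ vertices with average degree at least $20$ contains a theta with $O(L)$ edges. Indeed, pass to minimum degree $10$, and take the first ball around a vertex which is at most twice as large as the preceding one. It spans more than twice as many edges as it has vertices. So two fundamental cycles of its breadth-first search tree share an edge, and their union is a theta.

For each vertex of $H_2$, join two of its neighbours in $\Gamma_2$. This gives a multigraph on $T_2$ with average degree at least $40$ and maximum degree at most $60s$. Applying the preceding observation greedily, we find any moderate number of disjoint thetas in $\Gamma_2$, each with $O(L)$ edges and with all three paths of even length.

Colour the $c$th path of such a theta alternately with $c$ and $c+1$, starting from a common end. To \emph{flip} it, exchange the two colours on each path. Before and after the flip, colour $c$ forms the two perfect matchings of one cycle. So its directed edges change from $u_iv_i$ to $u_iv_{i+1}$, with indices modulo some $h=h_c\ge2$. Add links of colour $c$ as follows.
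\begin{itemize}
\item If $h$ is odd, link $v_i$ to $u_{i+1}$ for $1\le i<h$. In both states we get a single path from $u_1$ to $v_h$.
\item If $h$ is even, link $v_i$ to $u_{i+1}$ for $2\le i<h$. We get paths from $u_1$ to $v_1$ and from $u_2$ to $v_h$. After the flip we get paths from $u_1$ to $v_h$ and from $u_2$ to $v_1$, covering the same vertices.
\end{itemize}
Since $h_1+h_2+h_3$ is even, either one or all three of these numbers are even. In the first case, we name the colours so that the even one is any prescribed colour $c$. If two thetas are both of the second kind, we use the first as above. From the second we take one cycle, colour it alternately with the two colours other than $c$, and add links by the same rule. In each of these two colours we then link the two pairs of paths in series. Flipping the theta and the cycle together exchanges their ends twice.

Thus any two thetas yield a \emph{switch for $c$}. This is a system of paths in each colour, with exactly two paths in colour $c$. Flipping it exchanges the ends of these two paths. It preserves the ends of all other paths, and the set of vertices covered by each colour.

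Let $m=\lceil L^8\rceil$. For each $c$, link $m-1$ switches for $c$ into $m$ \emph{root paths} of colour $c$, so that the $i$th switch lies on root paths $i$ and $i+1$. The first vertices of these paths are the \emph{roots} of colour $c$.

\medskip\noindent\emph{Gadgets.}
Let $\ell=\lceil2L\rceil$, and let $\mathcal G$ be a maximal family of disjoint cycles of length at most $2\ell$ in $\Gamma_1$. We call them \emph{gadgets}. A graph on at most $n$ vertices without such a cycle has at most twice as many edges as vertices.

Let $X$ be canonical in $D$, with $t=x(\partial X)$ and $n_X=|X\cap(T_1\cup H_1)|$. Then $\Gamma_1[X]$ has at least $sn_X/4-2\beta st$ edges, and at most $2n_X$ of them avoid all gadgets. A gadget meets at most $120\ell s$ edges, and at most $2\beta st$ gadgets cross $X$. Hence the number of gadgets inside $X$ is at least
\begin{equation}\label{many}
\beta|X|/(600\ell)-3\beta st.
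\end{equation}
In particular, $|\mathcal G|=L^{\omega(1)}$. Let $J=16\ell$, and choose $I=O(L)$ with $L^7\le2^{-I}|\mathcal G|<2L^7$.

Independently give each gadget the type $(i,j,c)\in[I]\times[J]\times\mathbb Z_3$ with probability $2^{-i}(J+j)/(6J^2)$, and otherwise leave it unused. We call $i$ its \emph{level} and $j$ its \emph{layer}. Colour it alternately with $c$ and $c+1$, and declare one edge of colour $c$ \emph{special}. All its other edges are \emph{ordinary}. To flip a gadget is to exchange its two colours.

In each colour we add the following families of disjoint links. All edges and roots mentioned have that colour.
\begin{enumerate}
\item[(L1)] For $j<J$, the heads of all ordinary edges of level $i$ and layer $j$ are linked to tails of ordinary edges of level $i$ and layer $j+1$.
\item[(L2)] The heads of all ordinary edges of level $i$ and layer $J$ are linked to tails of special edges of level $i+1$ if $i<I$, and to roots if $i=I$.
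\item[(L3)] All vertices of $A$ are linked to tails of special edges of level $1$. All vertices of $A'$ receive links from heads of special edges of level $1$.
\end{enumerate}

\begin{claim}
Whp all these families satisfy \eqref{hall}.
\end{claim}

\begin{proof}
Consider (L1), or (L2) with $i<I$. Let $\sigma,\tau\in[0,\ell]$ be the numbers of vertices which one gadget contributes to $S$ and $T$. In (L1) we have $\EE\tau/\EE\sigma=(J+j+1)/(J+j)$. In (L2) we have $\EE\sigma\le2^{-i}/24$ and $\EE\tau\ge2^{-i}/12$. In both cases $\EE\tau-\EE\sigma\ge\EE\tau/(3J)$. For $\lambda=1/(12J\ell)$ it follows that
\[\EE e^{\lambda(\sigma-\tau)}\le1+\lambda\EE(\sigma-\tau)+\lambda^2\ell\,\EE(\sigma+\tau)\le1-\lambda\EE\tau/(6J).\]
Let $X$ be canonical and nontrivial. The gadgets inside $X$ contribute more than $\sqrt\beta t/2$ to $|S\cap X|-|T\cap X|$ with probability at most $e^{-\lambda\sqrt\beta t/2}$, which permits a union bound. The gadgets crossing $X$ contribute at most $2\beta s\ell t\le\sqrt\beta t/2$. For $X=V$, the failure probability is $e^{-\Omega(L^3)}$, because $\EE\tau\ge2^{-I}/(6J)$.

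In (L2) with $i=I$, we have $\EE|S|\le L^7$, so whp $|S|\le m$. This suffices.

In (L3), by (P2) we need only consider sets with $4\alpha|X|>\sqrt\beta t$. By \eqref{many}, such a set contains $\Omega(\beta|X|/\ell)$ gadgets. Each has a special edge of level $1$ in the given colour with probability at least $1/12$. So there are at least $4\alpha|X|$ such edges, except with probability $e^{-\Omega(\beta|X|/\ell)}$. Since $|X|\ge t/2$, a union bound applies again.
\end{proof}

Let $F_c$ consist of all edges of colour $c$ in switches, gadgets and links. These are three edge-disjoint linear forests in $\Gamma$. As matchings in $B(D)$, they avoid $U$.

\medskip\noindent\emph{Completing the forests.}
Let $U_c$ be the set of vertices of $B(D)-U$ not covered by $F_c$. Consider the maximal paths of $F_c$, including isolated vertices, which contain no touched vertex and no special edge of level $1$. If such a path goes from $u$ to $v$, pair $u^-$ with $v^+$. The other vertices of $U_c$ are free. They include $A_0^-$ and $(A')^+$.

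Restrict $x$ to $U_c$, and delete the edges of $\Gamma$ and the edges joining a pair. Call the result $x'$. All lost edges meet $Q$, and the edges deleted inside $U_c$ have tiny weight at each vertex. Put $z=1_{U_c}-\deg x'$. Then $|z(v)|\le\sqrt q$ by (P1). Since
\[z=\deg(x-x')-\deg F_c-1_U,\]
property (P3) gives $|z[X]|\le3\sqrt q\,x(\partial X)$ for canonical $X$.

Apply Lemma~\ref{correct}, with $W$ consisting of both copies of $V\sm Q$. Here $p=1/2$ and $P'=O(1)$, so we obtain a robust fractional perfect matching of $U_c$ which is at least $x'/2$. In it, every vertex sends weight at least $\alpha/8$ to free vertices. Let $y_c$ be the matching then given by Lemma~\ref{acyclic}. Round the three weightings $\lceil L^3\rceil y_c$ disjointly, and take a perfect matching $F_c'$ from each. We show that $F=\bigcup_c(F_c\cup F_c')$ is an absorber.

\medskip\noindent\emph{Merging the cycles.}
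Given $N_1,N_2,N_3$, let colour $c$ be the $1$-factor $F_c\cup F_c'\cup N_c$. Call one of its cycles \emph{$i$-anchored} if it contains a root of its colour or a special edge of level at least $i$.

Initially all cycles are $1$-anchored. Indeed, a cycle using $N_c$ contains a vertex of $A$, because $N_c$ is acyclic, and then (L3) applies. Any other cycle consists of maximal paths of $F_c$ on untouched vertices, joined by edges of $F_c'$. Labels cannot increase all the way around it, so one of these paths contains a special edge of level $1$.

Suppose that all cycles are $i$-anchored and that only gadgets of lower levels have been flipped. Call the heads and tails of the ordinary edges of level $i$ \emph{active} in their colour. By (L1) and (L2), the following holds.
\begin{enumerate}
\item[$(*)$] Following a colour from one of its active heads, we pass through gadgets of increasing layers until we reach a special edge of level $i+1$ or a root.
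\end{enumerate}
Let $\mathcal C$ be a cycle, of colour $c$, which is not $(i+1)$-anchored. It contains the special edge $uv$ of an unflipped gadget of level $i$, and by $(*)$ it contains no active head. Flip this gadget. In colour $c+1$, its active tails are matched to its active heads in a new way. The same happens in colour $c$, except that one active tail now goes to $v$, follows $\mathcal C$ to $u$, and continues to an active head.

Thus $(*)$ persists. Every new cycle contains an active head, so it is $(i+1)$-anchored. Later flips at this level leave the inserted path $\mathcal C-uv$ intact, since it has no ordinary edge of level $i$ and stays on an $(i+1)$-anchored cycle. Repeating this step makes all cycles $(i+1)$-anchored.

After level $I$, every cycle contains a root, and hence a whole root path. Now go through the switches one by one. Flip a switch for $c$ exactly when its two paths of colour $c$ lie on different cycles. This merges those cycles. In the other colours it changes neither the number of cycles nor the way they partition the vertices outside the switch. Consecutive root paths share a switch, so in the end each colour is a Hamilton cycle.
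\end{proof}

\begin{corollary}\label{fixed}
There is a constant $C_0\ge1$ such that, for large $n$, the conclusion of Lemma~\ref{absorber} holds with probability at least $1-n^{-10}$ in every $L^{C_0}$-good regular digraph. In particular, such digraphs are Hamiltonian.
\end{corollary}

\begin{proof}
A sequence of counterexamples with $C_0\to\infty$ would contradict Lemma~\ref{absorber}. For Hamiltonicity, take $w=0$ and $M$ as in \eqref{thin}.
\end{proof}

From now on, fix $r=\lceil L^{C_0+3}\rceil$. Let $y$ be a fractional perfect matching whose components are networks. A graph obtained by rounding $ry$ will be called a \emph{host}. Whp its multiplicities are at most $L^2$ and it satisfies Lemma~\ref{round}. Every cut of a digraph is a cut of its double cover. So, by Fact~\ref{weak}, any identification of the two parts which makes $y$ a good digraph makes the host an $L^{C_0}$-good digraph.

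\section{Finding an almost covering by Hamilton cycles}\label{s5}

We now cover almost all edges. The leftover must be sparse in every cut, and not only at every vertex.

\begin{lemma}\label{almost}
Let $D$ be a good $d$-regular digraph, and let $\rho\le d/10$ be an integer with $d/\rho$ moderate. Then $D$ has $d-\rho$ edge-disjoint Hamilton cycles such that the remaining digraph $\Lambda$ satisfies $|\partial_\Lambda X|\le2\rho\,x(\partial X)$ for all $X\subseteq V^+\cup V^-$.
\end{lemma}

\begin{proof}
Let $\eps=\rho/d$ and $w=\eps/(100r)$, and fix a thin $M$. We first describe one random trial.

Declare the edges of $M$ \emph{seeds} independently. A seed selects itself and the next nine edges along its cycle. Then retain each selected edge independently with probability $9/10$. On each cycle, choose a common seed probability so that every edge is retained with probability $w$. Let $W\subseteq V^+\cup V^-$ be the union of the retained edges, and let $U$ be its complement. Let $W^\circ$ consist of the vertices of $W$ whose twin is in $W$. These sets are local.

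Given that an edge is selected, a specified neighbour on its cycle is selected with probability at least $9/10$. Hence $\PP(v\in W^\circ\mid v\in W)\ge0.8$. By Harris's inequality, any two vertices lie in $W^\circ$ with probability at least $w^2/2$. So Lemma~\ref{sub} gives a fractional perfect matching $y'$ of $W$, all of whose edges meet $W^\circ$.

Apply Lemma~\ref{sub} also to $U$, with $U^\circ=U$. A vertex lies in $U$ and has its twin in $W$ with probability at least $w/10$. By concentration, we may therefore apply Lemma~\ref{acyclic} to the resulting matching, with the twins in $U$ as pairs. We obtain a robust fractional perfect matching $y$ of $U$ whose support has no directed cycle. Up to tiny relative errors, $\EE y=(1-w)x$ and $\EE y'=wx$.

\begin{claim}\label{contract}
Whp the following holds for every acyclic perfect matching $N$ of $U$. Contracting the paths of $N$ turns $y'$ into a good digraph.
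\end{claim}

\begin{proof}
The double cover of this digraph is $(B[W],y')$, whose components are networks. Let $V^\circ=\{v:v^+\in W^\circ\}$. Its vertices are not contracted and every edge meets $V^\circ$, so there are no loops. By the proof of Lemma~\ref{sub}, every vertex has weight at least $1/4$ to $V^\circ$.

Consider a cut of weight $b$. Apply Proposition~\ref{induced} to $V^\circ$ in $D$, and recall that $y'\ge x/2$ there. For some moderate $P$, either $b\ge K/P$, or one side $Y$ has $|Y\cap V^\circ|\le Pb$. In the second case, $|Y|/4\le b+2Pb$. Now use Fact~\ref{weak}.
\end{proof}

Perform $J$ independent trials, obtaining $y_j$ and $y_j'$. Choose integers $k_j$, as equal as possible, with sum $d-\rho$. The ratios $y_j/x$ and $y'_j/x$ are moderate. So if $J$ is a sufficiently large power of $L$, then whp every edge satisfies
\[\sum_jk_jy_j(e)=1-\eps\pm2w,\qquad\sum_jk_jy_j'(e)\le2w.\]
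Round each $k_jy_j$ with accuracy $\eps/10$, and make $k_j$ hosts from each $y'_j$. All this can be done disjointly, since $(1+\eps/10)(1-\eps+2w)+5rw/2\le1$.

Split the rounding of $k_jy_j$ into $k_j$ perfect matchings. They are acyclic. By Claim~\ref{contract} and Corollary~\ref{fixed}, each extends to a Hamilton cycle of $D$ using its own host.

No edge of $\Lambda$ was fixed in a rounding of some $k_jy_j$. Given the trials, the edges have this property independently, each with probability at most $1.2\eps$. Lemma~\ref{sample} gives $|\partial_\Lambda X|\le2\eps|\partial_DX|$, as required.
\end{proof}

\section{Covering the leftover}\label{s6}

\begin{lemma}\label{reserve}
For every sufficiently large constant $a$, the following holds. Let $D$ be a good $d$-regular digraph and let $\rho=3\lfloor d/L^a\rfloor$. Then $D$ has a regular spanning subdigraph $R$ such that
\begin{enumerate}
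\item[(R1)] $R$ contains at most half of each cut of $B(D)$, and
\item[(R2)] $R\cup\Lambda$ has a Hamilton decomposition for every spanning $\rho$-regular $\Lambda\subseteq D-R$ which satisfies $|\partial_\Lambda X|\le4\rho\,x(\partial X)$ for all $X\subseteq V^+\cup V^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
All moderate quantities in this proof are independent of $a$. Fix $M$ as in \eqref{thin}, and let $m=\lceil2L^{800}\rceil$. Label the edges of $M$ independently and uniformly with $0,\dots,m$. This partitions $V^+\cup V^-$ into sets $V_0,\dots,V_m$. Independently, for each $g\le m^2L^2$, let $W_g$ be a union of edges of $M$, each taken independently with probability $1/m$.

The \emph{bags} are the sets $W_g$, $W_g'=W_g\cup V_0$ and $U_i=V_i\cup V_0$. We declare the following pairs of bags \emph{adjacent}:
\[(W_g,W_g'),\qquad(W_g',U_i)\ \text{ for }i\ge0,\qquad(U_i,U_0)\ \text{ for }i\ge1.\]

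Whp, for every edge $u^+v^-$ there is a $g$ with $u^+,v^-\in W_g$ and $u^-\notin W_g$. Also, whp each $v\notin V_0$ can be given a neighbour $\pi(v)\in V_0$ so that the edges $v\pi(v)$ form a graph $S$ with
\begin{equation}\label{stars}
|\partial_SX|\le2mL^3x(\partial X)\quad\text{for all }X.
\end{equation}
Indeed, choose these edges from a sample with probabilities $mL^3x_e$, and use Lemma~\ref{sample}.

\medskip\noindent\emph{The reserve.}
Let $k=P\rho$, where $P$ is a sufficiently large moderate integer. For each adjacent pair $U,U'$ we reserve a $2k$-regular graph on $U\cap U'$, called its \emph{pool}. We also reserve $k$-regular graphs on $U\sm U'$ and $U'\sm U$, omitting a set which is empty by definition.

To obtain these graphs, apply Lemma~\ref{sub} to the set in question and round. For the subset $U^\circ$ of that lemma, take the vertices whose twin is outside $U\cup U'$. The hypotheses hold because, for an edge $u^+v^-$, the edges of $M$ at $u^+$ and $v^-$ differ from those at $u^-$ and $v^+$. Consequently, every edge reserved for this pair has an end whose twin lies in neither bag.

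Put $\rho_{U_i}=\rho$ for $i\ge1$, put $\rho_{U_0}=-(m-1)\rho$, and put $\rho_U=0$ for the other bags. Then $\sum_U\rho_U1_U$ is the constant function $\rho$. If $U$ belongs to $\nu_U$ adjacent pairs, let $k_U=k\nu_U+\rho_U$. This is a positive multiple of $3$.

For each bag $U$, make $k_U/3$ hosts from $x$, independently of the choice of the bags. By \eqref{thin}, $M$ is thin in each host. So by Corollary~\ref{fixed}, with probability $1-o(1)$, every host contains an absorber for its bag.

The probabilities with which one edge is used in all these roundings sum to a moderate multiple of $\rho/d$. This is at most $1/4$ if $a$ is large. Thus the roundings can be made disjoint: give each edge a uniform number in $[0,1]$, and allot disjoint intervals, first to the hosts and then to the other roundings.

Let $R$ be the union of the absorbers and of the graphs reserved for adjacent pairs. Lemma~\ref{sample} gives (R1). The degree of $R$ at $v\in V^+\cup V^-$ is
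\[\sum_{U\ni v}k\nu_U+\sum_{U\not\ni v}k_U=\sum_Uk_U-\rho,\]
so $R$ is regular.

\medskip\noindent\emph{Distributing the leftover.}
Given $\Lambda$, assign each of its edges $u^+v^-$ to a bag $W_g$ which contains both ends and avoids $u^-$. Let $z_g$ be the degree vector of the edges assigned to $W_g$. For each adjacent pair $U,U'$, assign the graph on $U\sm U'$ to $U$ and the graph on $U'\sm U$ to $U'$.

Let $z$ be an integer vector supported on $U\cap U'$. To \emph{transfer $z$ from $U$ to $U'$}, split their pool into graphs with degrees $k-z$ and $k+z$, and assign these to $U$ and $U'$ respectively. This is possible whenever $|z[X]|\le P_0\rho\,x(\partial X)$ for all $X$, where $P_0$ is moderate and $P$ was chosen large in terms of $P_0$. Indeed, by robustness and Lemma~\ref{round}, the pool then has at least $2|z[Y]|$ edges in each of its cuts $\partial Y$. So we can start from weights $1/2$ and apply Lemma~\ref{flow}.

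For $i\ge1$, let $z_{g,i}=\sum_{v\in V_i}z_g(v)(1_{\{v\}}+1_{\{\pi(v)\}})$. We use each pool once, and transfer
\begin{itemize}
\item $z_g$ from $W_g$ to $W_g'$;
\item $z_{g,i}$ from $W_g'$ to $U_i$ for $i\ge1$, and $z_g-\sum_{i\ge1}z_{g,i}$ from $W_g'$ to $U_0$;
\item $\sum_gz_{g,i}-\rho1_{U_i}$ from $U_i$ to $U_0$ for $i\ge1$.
\end{itemize}
Each vector has the required support. For the last one, this uses $\sum_gz_g=\rho$. The required bounds on $z[X]$ follow from the hypothesis on $\Lambda$ for $z_g$, from \eqref{stars} for $z_{g,i}$, and from \eqref{thin} for $1_{U_i}$.

Adding up the transfers, we see that each bag $U$ has received a $k_U$-regular graph on $U$. Every edge of this graph has an end whose twin is outside $U$. So it splits into $k_U$ acyclic perfect matchings of $U$. Giving three of them to each absorber for $U$ proves (R2).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s7}

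\begin{proof}[Proof of Theorem~\ref{main}]
If no constant works, there is a sequence of counterexamples with $C\to\infty$. Since $K\le n$, we have $n\to\infty$ and $K=L^{\omega(1)}$.

We first check that $D$ is good. The components of $B(D)$ are networks by (ii). Let $S\subseteq V$ have $t=x(\partial S)<K/2$. In each component of $B(D)$, take the smaller side of the cut given by $S^+\cup S^-$. By (ii), these sides have at most $2t$ vertices in total, and they meet all edges of the cut. Hence at most $2t<K$ vertices of $D$ meet all edges of $\partial S$. By (i), they include all of $S$ or all of $V\sm S$. Thus $t\ge\frac12\min\{|S|,|V\sm S|\}$, and $D$ is $K/2$-good.

Take $R$ and $\rho$ from Lemma~\ref{reserve}. By (R1) and Fact~\ref{weak}, $D-R$ is a good regular digraph of degree at least $d/2$. Lemma~\ref{almost} decomposes it into Hamilton cycles and a $\rho$-regular digraph $\Lambda$ with $|\partial_\Lambda X|\le4\rho|\partial_DX|/d$ for all $X$. By (R2), $R\cup\Lambda$ has a Hamilton decomposition. So $D$ has one, a contradiction.
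\end{proof}

For the corollaries we use the following observation.

\begin{fact}\label{one}
Suppose that a $d$-regular digraph has multiplicities at most $d/(4K)$, and that $|\partial X|\ge\frac d2\min\{|X|,2n-|X|,4K\}$ for all $X\subseteq V^+\cup V^-$. Then it satisfies (i) and (ii).
\end{fact}

Indeed, a separator with fewer than $K$ vertices would leave two sides with at least $3K$ vertices each. The cut around one side would have fewer than $2Kd$ edges.

\begin{proof}[Proof of Corollary~\ref{cover}]
The sum of the $k$ factors is a $k$-regular multidigraph containing $D$. Its multiplicities are at most $k-\delta+1$, and $k\le2n$. Apply Fact~\ref{one} and Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
In all cases $d\ge20K$. Recall that $|\partial X|\ge d|X|/2$ whenever $|X|\le d/2$.

In case (a), the second smallest Laplacian eigenvalue of $B(D)$ is at least $20K$. So $|\partial X|\ge10K|X|$ for $|X|\le n$, and Fact~\ref{one} applies. In case (d), every component of $B(D)$ is $K_{d,d}$, and (i) follows from the edge-connectivity.

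In cases (b) and (c), the underlying graph is connected and vertex-transitive. Its connectivity is at least two thirds of its valency \cite{Watkins}, so (i) holds. Suppose that (ii) fails in a component $Z$. Among the sets $X\subseteq Z$ with $|X|,|Z\sm X|>d/4$, choose one minimizing $|\partial X|$, and subject to this minimizing $|X|$. Then $0<|\partial X|<Kd/2$. A set with fewer than $Kd$ boundary edges has fewer than $2K$ or more than $d/2$ vertices. Thus $d/2<|X|\le|Z|/2$. By minimality, each vertex of $X$ has at least $d/2$ neighbours in $X$. In particular, $X$ has at least $d/2$ vertices in each of $V^+$ and $V^-$.

We claim that $X$ is a block for the automorphism group of $D$. Let $X'\ne X$ be an image of $X$ which meets $X$. We have
\[|\partial(X\sm X')|+|\partial(X'\sm X)|\le2|\partial X|,\qquad|\partial(X\cap X')|+|\partial(X\cup X')|\le2|\partial X|.\]
If $|X\sm X'|=|X'\sm X|>d/4$, the first inequality contradicts the choice of $X$. Otherwise both differences have fewer than $2K$ vertices, and the second inequality contradicts it. This proves the claim.

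In case (c), primitivity now forces $X=V^+\cup V^-$, which is impossible. In case (b), take an edge $e\in\partial X$ with end $v\in X$. The stabilizer of $X$ contains that of $v$, and it is transitive on the vertices of $X$ in the same part as $v$. So every edge in the orbit of $e$ at one of these vertices leaves $X$. This gives $|\partial X|\ge20K\cdot d/2$, a contradiction.
\end{proof}

\appendix
\section{Proof of Proposition \ref{induced}}

We describe each cut approximately by a canonical set and a small fingerprint, in the spirit of \cite{KW}. We first record three events which hold whp.

First, by concentration, $x(v,W)$ is within $p/100$ of its mean for every $v$. This mean is at least $p$.

Second, for a canonical set $X^*$, let $\mu(v)=\EE x(v,X^*\cap W)$. Call $v$ \emph{atypical} if $|x(v,X^*\cap W)-\mu(v)|>p/20$. We claim that, for every canonical $X^*$, the number of atypical vertices is a tiny multiple of $t^*=x(\partial X^*)$. Let $c_v$ be the weight from $v$ to the vertices of $W$ on the other side of $X^*$, and put
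\[\Phi=\sum_v\max\{|c_v-\EE c_v|-p/50,\,0\}.\]
By the first event, each atypical vertex contributes at least $p/50$. Only vertices with weight at least $p/50$ in $\partial X^*$ can contribute. There are $O(t^*/p)$ of them, and each has expected contribution $O(K^{-1/2})$. Changing one variable changes $\Phi$ by at most the weight of $\partial X^*$ at its vertices. These bounds are $O(1)$ and sum to $O(t^*)$. By McDiarmid's inequality and (C2), whp $\Phi\le K^{-1/10}t^*$ for all canonical $X^*$. This proves the claim.

Third, for an integer $j\ge\sqrt K$, let $\mathcal F_j$ be the family of all sets
\[\tilde X=\big\{v:\ \mu(v)+\sqrt K\,\big(x(v,S_1)-x(v,S_2)\big)\ge p/2\big\},\]
where $\mu$ comes from a canonical set with cut at most $3L^2j$, and $|S_1|,|S_2|\le2L^2j/\sqrt K$. This family does not depend on $W$, and it has size $\exp(O(L^3j/\sqrt K))$. By Lemma~\ref{conc}, whp, for every $j$ and every $\tilde X\in\mathcal F_j$ with $x(\partial\tilde X)\ge j/3$, we have
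\begin{equation}\label{net}
x(\tilde X\cap W,W\sm\tilde X)\ge\tfrac p2\,x(\partial\tilde X).
\end{equation}

Now fix $Y\subseteq W$, and let $b=x(Y,W\sm Y)$. Choose $X$ with $X\cap W=Y$ minimizing $t=x(\partial X)$.

Suppose first that $t\le\sqrt K$. After taking complements if necessary, we have $|X|\le2t$. Then each vertex of $Y$ sends weight at least $p/2$ to $W\sm Y$. So $t\le x(\partial Y)\le2|Y|\le4b/p$, as required.

Suppose next that $t>\sqrt K$, and assume for a contradiction that $b<p^2t/10^4$. Take $X^*$ from (C1). The sets $Z_1=Y\sm X^*$ and $Z_2=(X^*\cap W)\sm Y$ have size at most $L^2t$. Sample their vertices with probability $1/\sqrt K$. By Bernstein's inequality, we obtain sets $S_i\subseteq Z_i$ of size at most $2L^2t/\sqrt K$ with
\[|\sqrt K\,x(v,S_i)-x(v,Z_i)|\le p/40\quad\text{for all }v.\]
Let $\tilde X\in\mathcal F_{\lceil t\rceil}$ be the corresponding set. At a typical vertex $v$, the expression defining $\tilde X$ is within $p/10$ of $x(v,Y)$. So a typical vertex of $W$ at which $\tilde X$ and $Y$ disagree has weight at least $p/3$ in the cut between $Y$ and $W\sm Y$. Hence
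\[h:=|(\tilde X\cap W)\triangle Y|\le6b/p+o(pt)\le pt/100.\]
The minimality of $X$ gives $x(\partial\tilde X)\ge t-2h\ge t/2$. On the other hand,
\[x(\tilde X\cap W,W\sm\tilde X)\le b+2h<pt/4.\]
This contradicts \eqref{net}. \qed

\end{document}
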